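\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{definition}{Definition}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\B}{\mathsf B}
\newcommand{\eps}{\varepsilon}

\title{LOCAL LLL without a Degree Bound\\ in $\poly(\log\log n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give $\poly(\log\log n)$-round randomized LOCAL algorithms for two forms
of the constructive Lov\'asz Local Lemma in which the dependency degree plays
no role. The first is the general, asymmetric lemma with polynomial slack, for
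arbitrary events. It contains the recent theorem of Flin, Ghaffari,
Halld\'orsson, Maus and Nolin for the criterion $pd^{1000}<1$. The second is
the Erd\H{o}s--Lov\'asz criterion $ep(d+1)\le1-\eps$, for every $d$ and every
constant $\eps>0$, when each event reads at most $\poly(\log\log n)$ variables.
To our knowledge, no sublogarithmic bound was known in either setting.
Both results come from one stabilization lemma, which shortens the
Moser--Tardos process by also resampling a few events that are not violated.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

The Lov\'asz Local Lemma (LLL) is the standard way to turn a distributed
algorithm that usually succeeds at each node into one that succeeds at all
nodes~\cite{CP19}. Flin, Ghaffari, Halld\'orsson, Maus and
Nolin~\cite{FGHMN26} recently solved it in $\poly(\log\log n)$ rounds whenever
$pd^{1000}<1$, where $p$ is the largest event probability and $d$ is the
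largest dependency degree. This is polynomially close to the
$\Omega(\log\log n)$ lower bound~\cite{BFH16}.

Two large parts of the lemma lie outside that theorem. First, in the general
LLL, likely and unlikely events are mixed. The largest probability can then be
a constant while the degree is polynomial in $n$, so no condition on $p$ and
$d$ holds. Second, many classical applications have $pd=\Theta(1)$, and
polynomial slack changes their conclusions. For example, lists of size
$O(\Delta)$ in a coloring problem become lists of size $\poly(\Delta)$.
For these two settings we are aware only of general algorithms with at least
logarithmic round complexity~\cite{MT10,CPS17,Gha16}.

We obtain $\poly(\log\log n)$ rounds in the first setting under polynomial
slack, and in the second when events read few variables. We first fix the
model and the problem.

\paragraph{The LOCAL model.}
The vertices of a graph are processors with unique identifiers and private
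random bits. They know an upper bound $n$ on their number. In one synchronous
round, each processor exchanges messages of any length with its neighbors and
does any amount of computation. The cost of an algorithm is its number of
rounds.

\paragraph{The LLL problem.}
We are given independent random variables $\mathcal X$ and at most $n$ bad
events $A_v$, one for each vertex $v$ of a graph $G$. The event $A_v$ is
determined by a nonempty set $V_v\subseteq\mathcal X$, and $|V_v|$ is its
\emph{arity}. Events that share a variable are adjacent in $G$, which is also
the communication graph. We write $\Gamma[v]$ for the set consisting of $v$
and its neighbors. Vertex $v$ knows $A_v$ and the distributions of its
variables. The vertices must agree on an assignment under which no $A_v$
occurs. \emph{With high probability} (w.h.p.) means with probability at least
$1-n^{-\gamma}$, for any constant $\gamma$ chosen in advance.

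Our two main results are as follows.

\begin{theorem}[Asymmetric LLL]\label{thm:asym}
Suppose each vertex $v$ is given a positive integer $g_v$ such that
\begin{equation}\label{eq:asym}
 \sum_{u\in\Gamma[v]}e^{-g_u}\le g_v
 \qquad\text{and}\qquad
 \Prb[A_v]\le e^{-250g_v}.
\end{equation}
Then the LLL can be solved in $\poly(\log\log n)$ rounds w.h.p.
\end{theorem}

If $d\ge2$ and $pd^{1000}<1$, then $g_v=\lceil\ln(d+1)\rceil\le4\ln d$
satisfies~\eqref{eq:asym}. So Theorem~\ref{thm:asym} contains the main theorem
of~\cite{FGHMN26}. It also covers the usual asymmetric criterion with
polynomial slack,
\[
 \Prb[A_v]^{1/1000}\le y_v:=x_v\prod_{u\in\Gamma[v]\setminus\{v\}}(1-x_u),
 \qquad x_v\in(0,1/2].
\]
Indeed, $g_v=\lceil\ln(1/y_v)\rceil$ is at most $4\ln(1/y_v)$, and
$\sum_{u\in\Gamma[v]}e^{-g_u}\le x_v+\ln(x_v/y_v)\le g_v$.

\begin{theorem}[Erd\H{o}s--Lov\'asz criterion]\label{thm:classical}
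Let $k\ge1$ and $\eps\in(0,1)$ be known to the vertices. Suppose every event
has arity at most $k$, and
\begin{equation}\label{eq:mass}
 \sum_{u\in\Gamma[v]}\Prb[A_u]\le\frac{1-\eps}{e}\qquad\text{for every }v.
\end{equation}
Then the LLL can be solved in $\poly(k,1/\eps,\log\log n)$ rounds w.h.p.
In particular, this holds if $ep(d+1)\le1-\eps$, however large $d$ is.
\end{theorem}

Sinkless orientation on regular graphs of large constant degree satisfies both
criteria, so the $\Omega(\log\log n)$ lower bound~\cite{BFH16} applies to both
theorems.

We fall short of two natural goals. We do not prove the $O(\log\log n)$ bound
conjectured by Chang and Pettie~\cite{CP19} for bounded degree, and we make no
attempt to keep our exponents small. We also do not know whether the dependence
on $k$ in Theorem~\ref{thm:classical} can be removed.

Section~\ref{sec:preliminaries} collects notation and two standard tools.
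Section~\ref{sec:proof} proves both theorems. Related work and applications
are in Section~\ref{sec:context}.

\section{Preliminaries}\label{sec:preliminaries}

\paragraph{Graph notations.}
We write $\B_F(U,r)$ for the set of vertices within distance $r$ of $U$ in a
graph $F$, and $F[U]$ for the subgraph induced by $U$. In $F^b$, two distinct
vertices are adjacent if their distance in $F$ is at most $b$. The
\emph{weak diameter} of a vertex set in $F$ is the largest $F$-distance between
two of its members.

\paragraph{LLL notations.}
We use the resampling table of Moser and Tardos~\cite{MT10}. Every variable $x$
has independent samples $X_{x,0},X_{x,1},\dots$, drawn by one of the vertices
that read it. A \emph{position} $h$ gives each variable a counter $h(x)\ge0$,
and it stands for the assignment $x\mapsto X_{x,h(x)}$. Position $0$ has all
counters equal to zero.

A \emph{move} consists of a vertex $v$ and a type, \emph{forced} or
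\emph{free}. Playing it adds one to the counter of each variable in $V_v$.
A finite sequence of moves is \emph{legal at $h$} if, when it is played from
$h$, the event $A_v$ occurs just before each forced move at $v$. Free moves
need no justification.

The \emph{support} of a sequence is the set of vertices of its moves. A
sequence is \emph{connected} if its support induces a connected subgraph of
$G$. Two sequences \emph{touch} if their supports meet or are joined by an
edge. The \emph{components} of a sequence are its restrictions to the
components of the subgraph induced by its support. Different components share
no variables, so deleting some components of a legal sequence leaves it legal.

The \emph{depth} of a move is the largest $j$ for which it starts a subsequence
of $j+1$ moves whose consecutive vertices are equal or adjacent. The
\emph{shape} of a sequence is the set of triples (vertex, type, depth) of its
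moves. Of two moves at equal or adjacent vertices, the earlier is strictly
deeper. Hence moves of equal depth have distinct vertices, and the shape
determines the table entries that each move sees when we start at $0$.
Different moves see disjoint sets of entries. Therefore, the sequences of a
given shape are either all legal at $0$ or all not, and
\begin{equation}\label{eq:shape}
 \Prb[\text{a given shape is legal at }0]
 =\prod_{\text{forced moves, at }v}\Prb[A_v].
\end{equation}
The \emph{forest} of a shape attaches each move of depth $j\ge1$ to one move of
depth $j-1$ at an equal or adjacent vertex. Its roots are the moves of depth
$0$. The forest, labeled with vertices and types, determines the shape.

\begin{lemma}[Decomposition under bounded independence; a corollary
of~\cite{FGHMN26,RG20}]\label{lem:decomposition}
Let $F$ have at most $n$ vertices, and suppose no component of $F$ contains
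more than $N\ge2$ independent vertices. In $\poly(\log N,\log\log n)$ rounds,
w.h.p., we can partition $F$ into clusters of weak diameter $\poly(\log N)$ and
color them so that adjacent clusters get different colors. The number of colors
is at most a value $\chi_0=O(\log N)$ that depends only on $N$.
\end{lemma}

The short derivation is in Appendix~\ref{sec:appendix}.

\begin{lemma}[Maximal independent set~\cite{Gha16,RG20,GHMN26}]\label{lem:mis}
In a graph with at most $n$ vertices and degree at most $\Delta$, a maximal
independent set can be found in $O(\log\Delta)+\poly(\log\log n)$ rounds w.h.p.
\end{lemma}

\section{Proof}\label{sec:proof}

\subsection{Proof outline}\label{sec:outline}

The Moser--Tardos algorithm plays only forced moves. It is slow because each
resampling can cause the next, along a chain of length $\Theta(\log n)$.
Free moves let us enter such a chain in the middle: we pretend that the chain
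has arrived, and play the forced moves that follow. As long as forced moves
carry a constant fraction of a suitable weight, a union bound still limits
every connected part of the history to weight about $\log n$.

Our algorithm plays short sequences of this kind, called \emph{bundles}.
It goes through the colors of a network decomposition. Each cluster plays
bundles near itself until none is left, and later colors demand a slightly
larger fraction of forced weight. Suppose later activity reached a finished
cluster. Ball growing would then cut a bundle out of that activity, with a
slightly smaller fraction, and the cluster would already have played it. This
is the stabilization lemma (Lemma~\ref{lem:stabilization}). It makes no
reference to degrees.

It remains to decompose the region in which bundles can occur. In our two
settings this region need not shatter into small components.

In the asymmetric setting, many copies of one unlikely event can occur
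together, each next to its own set of violated likely events. We therefore sort
bundles by weight. We show that shattering holds for each weight class once
heavier bundles are ignored, and we combine the decompositions of the classes.

Under the Erd\H{o}s--Lov\'asz criterion, violated events can percolate. For
instance, mark each vertex of a regular graph with probability $\sqrt p$, and
forbid edges with two marked ends. A violated event then has about $\sqrt d$
violated neighbors. We first forbid all partial assignments that make many
violations likely, which barely changes the sums in~\eqref{eq:mass}. After
that, restricting each variable to a small random set of values preserves the
criterion and makes the degree small. A short warm-up then shatters the
region.

\subsection{Stabilization via free moves}\label{sec:stabilization}

Fix positive integers $K$ and $g_v$, for $v\in V(G)$. A forced move at $v$
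weighs $g_v$, and a free move at $v$ weighs $Kg_v$. For a sequence or set of
moves $\sigma$, let $w(\sigma)$ be its total weight and $f(\sigma)$ the weight
of its forced moves.

\begin{definition}[Good sequences, bundles, tame tables]
A sequence is \emph{capped} if every forced move at a vertex $v$ is followed,
at some later time, by a move in $\Gamma[v]$. A nonempty capped sequence
$\sigma$ is \emph{$\theta$-good} if $f(\sigma)\ge\theta w(\sigma)$.
A \emph{$(\theta,r)$-bundle} is a $\theta$-good sequence whose support induces
a connected subgraph of diameter at most $r$. The table is \emph{$N$-tame} if
every connected $\frac18$-good sequence that is legal at $0$ has weight at
most $N$.
\end{definition}

A \emph{history} is a concatenation of connected $\frac14$-good sequences that
is legal at $0$. Each component of a history is again $\frac14$-good. So in an
$N$-tame table,
\begin{equation}\tag{$\star$}\label{eq:history}
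 \textit{every component of every history has weight at most $N$.}
\end{equation}
In particular, all searches for bundles below can be limited to weight $N$.

\begin{lemma}[Stabilization]\label{lem:stabilization}
Let $N\ge2$ and $\chi\ge1$ be integers, and put
\[
 \eta=\frac1{8\chi+8},\qquad s=\Big\lceil\frac{2K}{\eta}\ln(4N)\Big\rceil,
 \qquad r=4s+2,\qquad R=(2s+1)(r+1).
\]
Suppose the table is $N$-tame and position $h_0$ is reached by a history.
Call a $(\frac14,R)$-bundle that is legal at $h_0$ a \emph{seed}. Let $U$ be
the union of the supports of all seeds, and let $H=G[U]$.

Suppose we are given a partition of $U$ into clusters of weak diameter at most
$T$ in $G$, colored with $\chi$ colors, such that distinct clusters of the same
color are at $H$-distance more than $2R+1$. Then in $O(\chi(T+R))$ rounds we
can find a position at which no $(\frac12,r)$-bundle is legal.
\end{lemma}

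\begin{proof}
Part~I shows how to cut a small good sequence out of a large one. Part~II gives
the algorithm, and Part~III proves it correct. The choice of $s$ ensures that
\begin{equation}\label{eq:growth}
 (1+\eta/K)^s\ge4N.
\end{equation}

\subsubsection*{Part I --- Cutting sequences}
Let $\sigma$ be capped and legal at $h$. Let $I\subseteq J$ be sets of its
moves, where $J$ contains every move whose vertex equals or is adjacent to the
vertex of a move in $I$. The \emph{cut} $\sigma[I,J]$ deletes the moves outside
$J$ and makes the moves in $J\setminus I$ free.

For each move of $I$, all moves at its own or an adjacent vertex survive. So it
sees the same counters as before, and the cut is capped and legal at $h$.
Moreover,
\begin{equation}\label{eq:cut}
 f(\sigma[I,J])=f(I),\qquad w(\sigma[I,J])\le w(I)+K\,\big(w(J)-w(I)\big).
\end{equation}

\begin{claim}\label{clm:around}
Let $\sigma$ be a concatenation of $(\theta,r)$-bundles that is legal at $h$
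and has weight at most $N$. Let $\tau$ be one of these bundles. Then some
$(\theta-\eta,R)$-bundle of weight at most $2N$ is legal at $h$, and its
support contains that of $\tau$ and is contained in that of $\sigma$.
\end{claim}

\begin{proof}
Let $I_0$ be the set of moves of $\tau$. Let $I_{j+1}$ consist of the moves of
all bundles in $\sigma$ that touch a bundle in $I_j$. By~\eqref{eq:growth},
some $j<s$ has $w(I_{j+1})\le(1+\eta/K)\,w(I_j)$.

By~\eqref{eq:cut}, the cut $\sigma[I_j,I_{j+1}]$ has weight at most
$(1+\eta)w(I_j)\le2N$. Since $I_j$ consists of whole bundles, the forced weight
of the cut is at least $\theta w(I_j)$. So the cut is $(\theta-\eta)$-good. Its
support is connected and has diameter at most $2s(r+1)+r\le R$.
\end{proof}

\begin{claim}\label{clm:shrink}
Let $\sigma$ be $\theta$-good, legal at $h$, and of weight at most $2N$. Then
some $(\theta-\eta,r)$-bundle is legal at $h$, and its support is contained in
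that of $\sigma$.
\end{claim}

\begin{proof}
Let $S$ be the support of $\sigma$. We identify a subset $I\subseteq S$ with
the set of moves at its vertices, and write $I^+=S\cap\bigcup_{v\in I}\Gamma[v]$.

We partition $S$ into groups. While the set $S'$ of ungrouped vertices is
nonempty, let $I_0$ consist of one vertex of $S'$, and put
\[
 I_{j+1}=\{u\in S':\{u\}^+\cap I_j^+\ne\varnothing\}.
\]
By~\eqref{eq:growth}, some $j<s$ has $w(I_{j+1}^+)\le(1+\eta/K)\,w(I_j^+)$.
Make $I_{j+1}$ a group, and call $I_j^+$ its kernel. Every vertex $u$ that
remains ungrouped has $\{u\}^+$ disjoint from this kernel. Hence the kernels
are pairwise disjoint, and summing over the groups $I$ gives
$\sum_I w(I^+)\le(1+\eta/K)\,w(\sigma)$.

By~\eqref{eq:cut}, the cuts $\sigma[I,I^+]$ have total weight at most
$(1+\eta)w(\sigma)$ and total forced weight $f(\sigma)$. So one of them is
$(\theta-\eta)$-good. Its support $I^+$ induces a connected graph in which
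every vertex is within distance $2s+1$ of the initial vertex. Its diameter is
therefore at most $r$.
\end{proof}

\subsubsection*{Part II --- The algorithm}
Put $\theta_i=\frac14+2i\eta$, so that $\theta_{\chi+1}=\frac12$. We start at
$h_0$ and run phases $i=1,\dots,\chi$. In phase $i$, each cluster $Q$ of color
$i$ gathers the events, table entries and counters of its \emph{region}
$\B_H(Q,R)$. As long as some $(\theta_i,r)$-bundle supported in the region is
legal at the current position, the cluster plays one. Let $h_i$ be the position
after phase $i$.

Regions of the same color are disjoint and nonadjacent in $H$. They are also
nonadjacent in $G$, because $H$ is an induced subgraph. So they share no
variables, and we may regard the bundles of a phase as played one after
another. They extend the history that led to $h_0$. By~\eqref{eq:history},
every cluster stops. Its loop is a local computation, so a phase takes $O(T+R)$
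rounds. After phase $i$,
\begin{equation}\label{eq:finished}
 \textit{no $(\theta_i,r)$-bundle supported in a region of color $i$ is legal
 at $h_i$.}
\end{equation}

\subsubsection*{Part III --- No bundle survives}
Suppose a $(\frac12,r)$-bundle $\tau$ is legal at $h_\chi$. Append it to the
history, and keep only the component that contains $\tau$.
By~\eqref{eq:history}, this component has weight at most $N$. For
$0\le i\le\chi$, let $\sigma_i$ be its part that is played after $h_i$ is
reached. Then $\sigma_i$ is a concatenation of $(\theta_{i+1},r)$-bundles, it
ends with $\tau$, and it is legal at $h_i$.

Claim~\ref{clm:around}, applied to $\sigma_0$ and $\tau$, gives a seed whose
support contains that of $\tau$. So $\tau$ is supported in $U$, as are all
bundles played by the algorithm. Pick a vertex $v$ of $\tau$. Let $Q$ be its
cluster and $i$ the color of $Q$.

Now apply Claim~\ref{clm:around} to $\sigma_i$ and $\tau$. We get a
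$(\theta_{i+1}-\eta,R)$-bundle that is legal at $h_i$. Its support contains $v$
and lies in $U$, so it lies in $\B_H(Q,R)$. Claim~\ref{clm:shrink} turns it
into a $(\theta_i,r)$-bundle in the same region that is legal at $h_i$. This
contradicts~\eqref{eq:finished}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:asym}}\label{sec:asym}

We use the given weights $g_v$, with $K=1$ and $h_0=0$. For a vertex set $Z$,
let $g(Z)=\sum_{v\in Z}g_v$. The next claim is the only property of the table
that we need.

\begin{claim}\label{clm:count}
There is an integer $N_0=O(\log n)$ for which the following holds w.h.p. If
$G[Z]$ is connected, $\sigma$ is supported in $Z$ and legal at $0$, and
$\max\{w(\sigma),g(Z)\}\le40f(\sigma)$, then $f(\sigma)\le N_0$.
\end{claim}

\begin{proof}
Call a rooted tree labeled by vertices \emph{proper} if the children of each
node labeled $v$ have distinct labels in $\Gamma[v]$. Its weight is the sum of
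$g$ over its nodes. The sum of $e^{-2\cdot\text{weight}}$ over all proper trees
with root $v$ is at most $e^{-g_v}$. This follows by induction on the height,
since~\eqref{eq:asym} gives
\[
 e^{-2g_v}\prod_{u\in\Gamma[v]}(1+e^{-g_u})\le e^{-g_v}.
\]
Hence at most $e^{2W}$ forests of proper trees have a prescribed set of root
labels and weight at most $W$.

Fix the value $f=f(\sigma)$ and put $W=40f$. A spanning tree of $G[Z]$ is
proper, so there are at most $ne^{2W}$ choices of $Z$. For the forest of
$\sigma$, there are at most $2^W$ choices of roots in $Z$, then at most
$e^{2W}$ forests, and at most $2^W$ choices of types. The product is at most
$ne^{216f}$. By~\eqref{eq:shape}, each of these shapes is legal with
probability at most $e^{-250f}$. The failure probability is therefore at most
$n\sum_{f>N_0}e^{-34f}$.
\end{proof}

Assume from now on that the claim holds, and put $N=8N_0$. Taking $Z$ to be the
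support of $\sigma$ shows that the table is $N$-tame. Put
$J=\lfloor\log_2N\rfloor$ and $\chi=(J+1)\chi_0$, with $\chi_0$ from
Lemma~\ref{lem:decomposition}. This fixes the radius $R=\poly(\log\log n)$, the
seeds, the set $U$ and the graph $H$ of Lemma~\ref{lem:stabilization}. All
seeds can be found in $O(R)$ rounds.

\paragraph{Each weight class shatters.}
A seed has \emph{class} $j$ if its weight lies in $[2^j,2^{j+1})$, so
$0\le j\le J$. Let $T_j$ be the union of the supports of the seeds of class
$j$, and let $H_j=G[T_0\cup\dots\cup T_j]$.

\begin{claim}\label{clm:packing}
A component of $H_j$ contains at most $N$ pairwise nontouching seeds of class
$j$.
\end{claim}

\begin{proof}
Take $t\ge1$ such seeds and call them terminals. Consider all seeds of class at
most $j$ in the component. Scan them by decreasing class, and greedily extend
the terminals to a maximal family $\mathcal C$ of pairwise nontouching seeds.
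Each seed $\sigma$ touches a member $c(\sigma)\in\mathcal C$ of at least its
own class, where we take $c(\sigma)=\sigma$ for members. Thus
$w(\sigma)\le2w(c(\sigma))$.

Join $c(\sigma)$ to $c(\sigma')$ whenever $\sigma$ and $\sigma'$ touch. Since
we are inside one component of $H_j$, this makes $\mathcal C$ a connected
graph. Take a minimal subtree $\mathcal T$ that contains the terminals, and let
$W\ge t2^j$ be the total weight of its members. All its leaves are terminals,
so $\sum_{c\in\mathcal T}\max\{\deg_{\mathcal T}(c)-2,0\}\le t$.

For each edge of $\mathcal T$, pick two seeds $\sigma,\sigma'$ that define it.
The picked seeds have total weight at most
\[
 2\sum_{c\in\mathcal T}\deg_{\mathcal T}(c)\,w(c)
 \le4W+2t\cdot2^{j+1}\le8W.
\]
Their supports and those of the members of $\mathcal T$ form a connected set
$Z$ with $g(Z)\le9W$. The members of $\mathcal T$ do not touch each other, so
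their concatenation is legal at $0$. It has weight $W$ and forced weight at
least $W/4$. Claim~\ref{clm:count} gives $t\le W\le4N_0$.
\end{proof}

Put $D=2R+1$ and $b=D+2(D+1)J$, and let $F_j=H_j^{\,b}[T_j]$. If two seeds of
class $j$ touch, any two of their vertices are within $H_j$-distance $D\le b$.
So by Claim~\ref{clm:packing}, no component of $F_j$ has more than $N$
independent vertices. We apply Lemma~\ref{lem:decomposition} to each $F_j$.

\paragraph{Combining the classes.}
For $u\in U$, let $\ell(u)$ be the largest $j$ with $u\in T_j$. Each $v\in U$
chooses a \emph{center} $z(v)\in U$ that maximizes
\[
 (D+1)\,\ell(z)-\dist_H(v,z).
\]
The choice $z=v$ has nonnegative value, so $\dist_H(v,z(v))\le(D+1)J$.

Let $j=\ell(z(v))$. A vertex $u$ with $\ell(u)>j$ and
$\dist_H(v,u)\le\dist_H(v,z(v))+D$ would have a larger value than $z(v)$.
Therefore both $\B_H(v,D)$ and every shortest $H$-path from $v$ to $z(v)$ lie
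in $H_j$.

We put two vertices of $U$ in the same cluster if their centers have the same
value $j$ of $\ell$ and lie in the same cluster of $F_j$. The color of this
cluster is the pair formed by $j$ and the color in $F_j$. There are at most
$\chi$ colors, and the clusters have weak diameter $\poly(\log\log n)$ in $G$.

Suppose $v$ and $v'$ have the same color and $\dist_H(v,v')\le D$. By the
above, their centers are within $H_j$-distance $D+2(D+1)J=b$. So the centers
are equal or adjacent in $F_j$. Having the same color, they lie in the same
cluster, and so do $v$ and $v'$.

\paragraph{Finishing.}
Lemma~\ref{lem:stabilization} now gives, in $\poly(\log\log n)$ rounds, a
position at which no $(\frac12,r)$-bundle is legal. If some $A_v$ occurred
there, a forced move at $v$ followed by a free move at $v$ would be such a
bundle. Hence this position is a solution.\qed

\subsection{Proof of Theorem~\ref{thm:classical}}\label{sec:classical}

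We first reduce the degree to a function of $k$, $\eps$ and $\log n$, losing
only half of the slack. We then apply Lemma~\ref{lem:stabilization}.

\begin{lemma}[Degree reduction]\label{lem:reduction}
Under the assumptions of Theorem~\ref{thm:classical}, there is an integer
$M=O(k2^k\eps^{-3}\log n)$ for which the following holds. In $O(1)$ rounds,
w.h.p., we can construct an LLL with at most $nM^k$ events and closed
neighborhoods of size at most $M^k$ that satisfies~\eqref{eq:mass} with
$\eps/2$ in place of $\eps$. A round on its dependency graph costs $O(1)$
rounds on $G$. Each of its solutions gives a solution of the original LLL in
$O(1)$ rounds.
\end{lemma}

\begin{proof}
Call a nonempty set $S$ of variables a \emph{scope} if $S\subseteq V_v$ for
some $v$. Let $A_S$ be the union of the events $A_v$ with $V_v=S$. For values
$y$ on $S$, let $\Prb[\,\cdot\mid y]$ denote the probability when the variables
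in $S$ are fixed to $y$ and the others are sampled.

\paragraph{Forbidding dangerous partial assignments.}
Put $\Lambda=2^{k+2}/\eps$. By downward induction on $|S|$, define an event on
each scope $S$:
\[
 C_S=A_S\cup\Big\{y:\sum_{S'\supsetneq S}\Prb[C_{S'}\mid y]>\Lambda\Big\}.
\]
Markov's inequality gives
$\Prb[C_S]\le\Prb[A_S]+\Lambda^{-1}\sum_{S'\supsetneq S}\Prb[C_{S'}]$.
Let $m_v$ be the sum of $\Prb[C_S]$ over the scopes that meet $V_v$. If $S$
meets $V_v$, so does every $S'\supset S$, and each scope has at most $2^k$
subsets. Hence $m_v\le(1-\eps)/e+(\eps/4)m_v$, which gives
\begin{equation}\label{eq:newmass}
 m_v\le\frac{1-3\eps/4}{e}.
\end{equation}

Let $C_S^*$ be the event that $C_S$ occurs and no $C_{S'}$ with
$S'\subsetneq S$ does. An assignment that avoids every $C_S^*$ avoids every
$C_S$, and so every $A_v$. For each scope $S$ and \emph{all} values $y$ on $S$,
\begin{equation}\label{eq:spread}
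 \sum_{S'\supseteq S}\Prb[C^*_{S'}\mid y]\le\Lambda.
\end{equation}
Indeed, if $y\in C_S$, only the term $S'=S$ can be nonzero. If $y\notin C_S$,
that term is zero and the others sum to at most $\Lambda$. For
$S\subseteq V_v$, the event $C_S^*$ is defined using only the events in
$\Gamma[v]$, so $v$ can compute it in one round.

\paragraph{Sampling small domains.}
Let $t=\lceil8(\gamma+1)\eps^{-1}\ln n\rceil$ and
$M=\lceil48\Lambda kt/\eps\rceil$. For each variable $x$, draw independent
samples $Y_{x,1},\dots,Y_{x,M}$. In the new LLL, $x$ is replaced by a uniform
index in $[M]$, which selects one of these samples.

A \emph{cell} is a pair $(S,\iota)$ with $S$ a scope and $\iota\in[M]^S$. It is
\emph{bad} if the samples $(Y_{x,\iota(x)})_{x\in S}$ lie in $C_S^*$. For each
bad cell, the new LLL has the event that the indices on $S$ equal $\iota$. This
event has probability $M^{-|S|}$, and we host it at a vertex $v$ with
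$S\subseteq V_v$. Two new events are adjacent if their scopes meet, in which
case their hosts are equal or adjacent. A solution of the new LLL selects
samples that avoid every $C_S^*$.

Let $Z_v$ be the sum of $M^{-|S|}$ over the bad cells whose scopes meet $V_v$.
Condition on any values of any set of at most $kt$ samples, which we call
exposed. Cells that use no exposed sample contribute at most $m_v$ to the
conditional expectation of $Z_v$. Next fix a nonempty set $P$ of exposed
samples. On a scope $S'$, at most $M^{|S'|-|P|}$ cells have $P$ as their set of
exposed samples. So by~\eqref{eq:spread}, all cells with exposed set $P$
together contribute at most $\Lambda M^{-|P|}$. The conditional expectation of
$Z_v$ is therefore at most
\[
 m_v+\Lambda\big((1+1/M)^{kt}-1\big)\le m_v+\frac{2\Lambda kt}{M}
 \le\frac{1-5\eps/8}{e}=:\beta.
\]

For $i<t$, expand $Z_v^i$ as a sum over $i$-tuples of cells, and in each term
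condition on the samples of those cells. This gives
$\E[Z_v^{i+1}]\le\beta\,\E[Z_v^i]$, and so $\E[Z_v^t]\le\beta^t$. By Markov's
inequality,
\[
 \Prb\Big[Z_v>\frac{1-\eps/2}{e}\Big]
 \le\Big(\frac{1-5\eps/8}{1-\eps/2}\Big)^t\le e^{-\eps t/8}\le n^{-\gamma-1}.
\]

So w.h.p.\ $Z_v\le(1-\eps/2)/e$ for all $v$. The closed neighborhood of a new
event hosted at $v$ has total probability at most $Z_v$, which gives the
criterion. Every new event has probability at least $M^{-k}$, so at most $M^k$
events contribute to each $Z_v$. This gives both size bounds.
\end{proof}

\begin{lemma}\label{lem:smalldegree}
Let $d\ge2$. An LLL that satisfies~\eqref{eq:mass} and has $|\Gamma[v]|\le d$
for all $v$ can be solved in $\poly(\log d,1/\eps,\log\log n)$ rounds w.h.p.
\end{lemma}

\begin{proof}
Put $g_v=1$ for all $v$, and $K=\lceil28\eps^{-1}\ln(500d/\eps^2)\rceil$.

\paragraph{The table is tame.}
Consider the shape of a connected $\frac18$-good sequence with $a$ forced moves
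and $b$ free moves. Then $Kb\le7a$. Let $t=a+b$. The sequence is capped, so all
roots of its forest are free. It is connected, so fewer than $b$ extra edges,
each between moves at equal or adjacent vertices, turn the forest into a tree.

Number the moves by $1,\dots,t$. We obtain a \emph{description}: a tree on
$[t]$, a type and a vertex for each node, a set of roots, and a set of extra
edges. A description determines the depth of each node, and hence both the
shape and the numbering. So each shape has at least $t!$ descriptions, and no
two shapes share one.

There are $t^{t-2}\le e^t\,t!$ trees on $[t]$. The free nodes and the extra
edges can each be chosen in at most
$\sum_{i\le b}\binom ti\le(8/\eps)^be^{\eps t/8}$ ways, and the roots in at
most $2^b$ ways. Now sum the probability~\eqref{eq:shape} over the vertex
labels, working from the leaves towards node $1$. By~\eqref{eq:mass}, a forced
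node contributes a factor of at most $(1-\eps)/e$. A free node contributes at
most $d$. Node $1$ costs a further factor of at most $n$. The expected number
of legal shapes with parameters $a,b$ is thus at most
\[
 n\,e^t\Big(\frac8\eps\Big)^{2b}e^{\eps t/4}\,2^b
 \Big(\frac{1-\eps}{e}\Big)^a d^b
 \le n\,e^{-3\eps a/4}\Big(\frac{500d}{\eps^2}\Big)^b
 \le n\,e^{-\eps a/2}.
\]
The last step uses $b\le7a/K$. The weight of the sequence is at most $8a$.
Summing over $b\le a$ and $a>N/8$ shows that the table is $N$-tame w.h.p., for
some $N=O(\eps^{-1}\log(n/\eps))$.

Put $\chi=\chi_0$. This fixes $r$ and $R$ in Lemma~\ref{lem:stabilization}.
Let $D=2R+1$ and $L=3DK$. All of these are $\poly(\log d,1/\eps,\log\log n)$.

\paragraph{Warm-up.}
Call a $(\frac14,R)$-bundle \emph{light} if its weight is at most $L$. Starting
at $0$, repeat the following step $L$ times: find a maximal family of pairwise
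nontouching light bundles that are legal at the current position, and play
them. Let $h_0$ be the resulting position.

At most $(2d^L+1)^L$ light bundles contain a given vertex. So each step is a
maximal independent set problem on a graph of degree $\exp(O(L^2\log d))$, one
round of which costs $O(R)$ rounds on $G$. By Lemma~\ref{lem:mis}, the warm-up
fits in our time bound.

A light bundle that is legal after step $i$ touches a bundle played in step
$i$. Otherwise none of its counters changed in that step, so it was legal
before the step and the family was not maximal. By induction, a light seed is
attached to a chain of $L$ bundles, one from each step. Consequently, if any
seed is appended to the warm-up history, its component has weight at least $L$.

\paragraph{The seeds shatter.}
We show that no component of $G^D[U]$ has more than $N$ independent vertices.
Let $Y$ be a maximal independent set of a component. Then $G^{3D}[Y]$ is
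connected. Choose a seed through each vertex of $Y$. Since $D=2R+1$, these
seeds do not touch, and we can append all of them to the warm-up history.

Keep only the components of the extended history that meet $Y$. Say there are
$q$ of them. They are $\frac14$-good, and each weighs at least $L$. They can be
joined by $q-1$ paths of length at most $3D$ in $G$. Append a free move at each
inner vertex of these paths. This adds weight less than $3DKq=Lq$, so it at
most doubles the weight. The result is connected, $\frac18$-good and legal at
$0$. Its weight is at least $|Y|$, so tameness gives $|Y|\le N$.

Lemma~\ref{lem:decomposition}, applied to $G^D[U]$, now supplies the clusters
required by Lemma~\ref{lem:stabilization}. We obtain a position $h$ at which no
$(\frac12,r)$-bundle is legal.

\paragraph{Finishing.}
Starting at $h$, repeat $K$ times: find a maximal independent set of the
events that currently occur, and play a forced move at each of them. Suppose
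some $A_v$ still occurs afterwards. Append a forced move at $v$. Keep only this
move and the moves that lead to it through a subsequence whose consecutive
vertices are equal or adjacent.

The kept sequence is legal at $h$, because every earlier move that shares a
variable with a kept move is kept. By maximality, as in the warm-up, it
contains a move from each of the $K$ steps. Within its support, every vertex is
at distance at most $K$ from $v$. Appending one free move at $v$, of weight
$K$, makes it capped and $\frac12$-good. Since $2K\le r$, it is then a
$(\frac12,r)$-bundle that is legal at $h$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Apply Lemma~\ref{lem:reduction}, and solve the new LLL by
Lemma~\ref{lem:smalldegree} with $d=M^k$. Here
$\log d=O(k(k+\log(1/\eps)+\log\log n))$, and there are at most $nd$ events.
The total is $\poly(k,1/\eps,\log\log n)$ rounds.
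\end{proof}

\section{Further Context, Related Work, and Applications}\label{sec:context}

\subsection{History of LLL}

\paragraph{Existence and construction.}
The lemma is due to Erd\H{o}s and Lov\'asz~\cite{EL75}. Czumaj and
Scheideler~\cite{CS00} gave sequential algorithms for asymmetric instances with
polynomial slack. Moser and Tardos~\cite{MT10} made the full variable version
constructive. Slack in the exponent, as in Theorem~\ref{thm:asym}, is also the
assumption under which their algorithm was derandomized without a degree
bound~\cite{CGH13}.

\paragraph{Distributed algorithms.}
With constant slack, the Moser--Tardos algorithm takes $O(\log^2n)$ rounds.
Chung, Pettie and Su~\cite{CPS17} obtained $O(\log n)$ rounds when
$epd^2\le1-\eps$. Combined with~\cite{Gha16}, their work gives
$O(\log d\log n)$ rounds when $ep(d+1)\le1-\eps$. Under symmetric polynomial
criteria, sublogarithmic bounds were found first for small
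degree~\cite{FG17,RG20,Dav23}, and then for every degree~\cite{FGHMN26}.

\subsection{Relation to previous techniques}

\paragraph{Exponent amplification.}
The algorithm of~\cite{FGHMN26} repeatedly passes to a power of $G$. Its union
bounds cost powers of the maximum degree, which is what we cannot afford.
We use its ruling set lemma and its idea of bounding the independence number of
the remaining region instead of its size. We do not use its amplification
lemma.

\paragraph{Witnesses and free moves.}
The table and the tree count in Claim~\ref{clm:count} are those of Moser and
Tardos~\cite{MT10}. Shapes are a form of the stable set sequences of Kolipaka
and Szegedy~\cite{KS11}. Davies-Peck~\cite{Dav25} showed that a witness tree
can be truncated at a narrow layer, and stays unlikely even if that layer is
adversarial. He deduced a fast node-averaged algorithm. Free moves make such a
truncation something that the algorithm can play.

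\paragraph{Rising thresholds.}
Balliu et al.~\cite{BBD25} solve local potential problems on bounded-degree
graphs in $\poly(\log n)$ rounds. They apply improving sequences inside
clusters and demand a better improvement ratio in each phase.
Lemma~\ref{lem:stabilization} adapts this scheme to the resampling table, where
components of weight $O(\log n)$ make the radii doubly logarithmic.
Claim~\ref{clm:shrink} is the sparse cover argument of Awerbuch and
Peleg~\cite{AP90}.

\paragraph{Removing the degree.}
The steps specific to unbounded degree are Claim~\ref{clm:packing} and
Lemma~\ref{lem:reduction}. Choosing heavy witnesses first is in the spirit
of~\cite{CS00}, and we combine the classes by shifted distances as
in~\cite{MPX13}. Replacing many events by a common core resembles the plucking
of sunflowers~\cite{Raz85}. The moment bound that follows it is a simple form
of polynomial concentration~\cite{KV00}.

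\subsection{Further Corollaries}

In the hypergraph statements, two vertices can communicate if they lie in a
common edge, and $n$ bounds the numbers of vertices and edges.

\paragraph{Hypergraph coloring.}
A coloring of a hypergraph is \emph{proper} if no edge is monochromatic. The
first part below is the setting of~\cite{CS00}, and the second is the original
application of the lemma~\cite{EL75}.

\begin{theorem}
There is a constant $k_0$ such that the following colorings can be computed
w.h.p.
\begin{enumerate}
\item A proper $2$-coloring in $\poly(\log\log n)$ rounds, if all edges have
size at least $k_0$ and, for every $j$, each edge $f$ meets at most
$|f|\,2^{j/400}$ edges of size $j$.
\item A proper $q$-coloring of a $k$-uniform hypergraph of maximum degree
$\Delta$ in $\poly(k,1/\eps,\log\log n)$ rounds, if
$q^{k-1}\ge(e+\eps)k\Delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
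Color uniformly at random, with one event per edge. For the first part, put
$g_f=\lfloor|f|/400\rfloor$. For large $k_0$ we have
$2^{1-|f|}\le e^{-250g_f}$, and the sum in~\eqref{eq:asym} is at most
$e|f|\sum_{j\ge k_0}(2/e)^{j/400}\le g_f$. So Theorem~\ref{thm:asym} applies.
For the second part, the sum in~\eqref{eq:mass} is at most
$k\Delta q^{1-k}\le1/(e+\eps)$, so Theorem~\ref{thm:classical} applies.
\end{proof}

\paragraph{List coloring.}
Suppose each vertex has a list of colors, and each color in its list appears in
the lists of at most $\Delta$ neighbors. The degree of the graph may be much
larger than $\Delta$. Reed~\cite{Ree99} used the LLL to show that lists of size
$2e\Delta$ suffice for a proper coloring.

\begin{theorem}
If all lists have size at least $(2e+\eps)\Delta$, a proper list coloring can
be computed in $\poly(1/\eps,\log\log n)$ rounds w.h.p.
\end{theorem}

\begin{proof}
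Trim the lists to size $\ell=\lceil(2e+\eps)\Delta\rceil$ and choose colors
uniformly. Each edge has one event, of arity $2$. The events at one vertex have
total probability at most $\Delta/\ell$, so the sum in~\eqref{eq:mass} is at
most $2/(2e+\eps)$. Apply Theorem~\ref{thm:classical}.
\end{proof}

\paragraph{Star coloring.}
A \emph{star coloring} is a proper coloring in which no path on four vertices
uses only two colors. The following matches the existential bound of Fertin,
Raspaud and Reed~\cite{FRR04}.

\begin{theorem}
A graph of maximum degree $\Delta$ can be star colored with
$\lceil20\Delta^{3/2}\rceil$ colors in $\poly(\log\log n)$ rounds w.h.p.
\end{theorem}

\begin{proof}
Choose uniformly among $q=\lceil20\Delta^{3/2}\rceil$ colors. Each edge has the
event that it is monochromatic. Each path on four vertices has the event that
its first and third vertices agree, and so do its second and fourth. A vertex
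lies in at most $\Delta$ edges and $2\Delta^3$ such paths. So the sum
in~\eqref{eq:mass} is at most $4(\Delta/q+2\Delta^3/q^2)\le0.22<1/e$. Apply
Theorem~\ref{thm:classical} with $k=4$.
\end{proof}

\appendix
\section{Proof of the Preliminary Lemma}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:decomposition}]
We use two known results.
\begin{itemize}
\item By \cite[Lemma 2.1]{FGHMN26}, if every ball of radius $4$ contains at
most $N$ independent vertices, then in $\poly(\log N,\log\log n)$ rounds we can
w.h.p.\ find an independent set that is within distance $2$ of every vertex.
\item By \cite{RG20}, a graph whose components have at most $N$ vertices can be
partitioned deterministically, in $\poly(\log N)$ rounds, into clusters of weak
diameter $\poly(\log N)$ that are properly colored with $O(\log N)$ colors.
Identifiers of $O(\log n)$ bits cost at most a further factor $O(\log^*n)$
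\cite[Remark 2.10]{RG20}.
\end{itemize}

Apply the first result to $F$, and let $S$ be the independent set. Each
component of $F$ contains at most $N$ vertices of $S$. So the components of
$F^5[S]$ have at most $N$ vertices, and we can apply the second result to
$F^5[S]$. Each vertex of $F$ joins the cluster of a nearest vertex of $S$.
Adjacent vertices choose vertices of $S$ at distance at most $5$. Hence they
lie in the same cluster or in clusters of different colors. The weak diameter
in $F$ is still $\poly(\log N)$.
\end{proof}

\end{document}
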